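\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[The stability constant for the Sobolev inequality]{The optimal order of the gradient stability constant for the Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constant in the gradient stability estimate for the Sobolev inequality up to a universal factor, simultaneously for all $1<p<n$. We also prove sharp stability for the Sobolev inequality associated with an arbitrary norm, with a constant independent of the norm.
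\end{abstract}

\maketitle

\section{Introduction}

The Sobolev inequality bounds a function in terms of its gradient, and its sharp form is known for every norm. Let $n\ge2$, $1<p<n$, $p'=p/(p-1)$ and $p^*=np/(n-p)$. Let $\|\cdot\|$ be a norm on $\R^n$ with dual norm $H$, and let $S$ be the best constant in
\[
\|H(\na u)\|_p\ge S\|u\|_{p^*},\qquad u\in\dot W^{1,p}(\R^n).
\]
By \cite{Au,Ta} in the Euclidean case, and by \cite{CNV} in general, the extremal functions form the family
\[
\M=\big\{c\,(1+\lambda\|x-y\|^{p'})^{(p-n)/p}:\ c\in\R,\ \lambda>0,\ y\in\R^n\big\}.
\]
We normalize the \emph{asymmetry} and the \emph{deficit} of $u\neq0$ as
\[
A(u)=\inf_{v\in\M}\frac{\|H(\na u-\na v)\|_p}{\|H(\na u)\|_p}\le1,\qquad
\delta(u)=\frac{\|H(\na u)\|_p^p}{S^p\|u\|_{p^*}^p}-1 .
\]

For the Euclidean norm, the problem of bounding $A$ by $\delta$ goes back to Brezis and Lieb \cite{BL}, and Bianchi and Egnell \cite{BE} solved it for $p=2$. For general $p$, Cianchi, Fusco, Maggi and Pratelli \cite{CFMP} controlled the $L^{p^*}$ distance to $\M$. Figalli and Neumayer \cite{FN} for $p\geq 2$, and Neumayer \cite{Ne} for all $p$, upgraded this to a bound on $A$, with non-sharp exponents. Figalli and Zhang \cite{FZ} then proved $A^\alpha\le C(n,p)\,\delta$ with the optimal exponent
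\[
\alpha=\max\{2,p\}.
\]
Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} showed that $C(n,2)$ has order $n$. Recently Zhou and Zou \cite{ZZ} showed that $C(n,p)$ has order $n$ for each fixed $p$, with a factor depending on $p$. Our first result gives the order of the constant in both parameters at once.

\begin{theorem}\label{T1}
For the Euclidean norm, let $\mathsf C(n,p)$ be the smallest constant such that $A(u)\le \mathsf C(n,p)\,\delta(u)^{1/\alpha}$ for all $u$. There are universal constants $c,C>0$ such that, for all $n\ge2$ and $1<p<n$,
\[
c\Big(n^{1/\alpha}+\frac1{(p-1)\sqrt n}\Big)\le \mathsf C(n,p)\le C\Big(n^{1/\alpha}+\frac1{(p-1)\sqrt n}\Big).
\]
\end{theorem}

Thus for $p\le2$ the best constant in $\delta\ge c(n,p)A^2$ is comparable to $\min\{1/n,\ n(p-1)^2\}$, and it changes behavior at $p-1\approx1/n$. There is no degeneration as $p\to n$.

Our second result holds for every norm. Suppose $\|u\|_{p^*}=\|v\|_{p^*}=1$, where $v\in\M$ is centered at $y$. The field $X_v=-p\,\mathrm{sign}(v)H(\na v)^{p-1}\frac{x-y}{\|x-y\|}$ is a subgradient of $H^p$ at $\na v$. We measure the distance between the gradients by the integral of the corresponding convexity remainder,
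\[
D(u,v)=S^{-p}\int H(\na u)^p-H(\na v)^p-X_v\cdot(\na u-\na v)\,dx .
\]
The Euler--Lagrange equation $-\dv X_v=pS^p|v|^{p^*-2}v$ gives
\begin{equation}\label{D}
D(u,v)=\delta(u)+p\Big(1-\int|v|^{p^*-2}v\,u\,dx\Big)\ge\delta(u).
\end{equation}

\begin{theorem}\label{T2}
There is a universal constant $C$ such that, for every norm, all $1<p<n$, and all $u\in\dot W^{1,p}(\R^n)$ with $\|u\|_{p^*}=1$,
\[
\inf\{D(u,v):v\in\M,\ \|v\|_{p^*}=1\}\le C^p\,n^4\,(n+p')\,\delta(u).
\]
For the Euclidean norm the factor $n^4$ can be omitted.
\end{theorem}

No smoothness or strict convexity of the norm is assumed, and by \eqref{D} the power of $\delta$ is optimal. In the Euclidean case with $p\ge2$, $D$ is comparable to the two-term remainder of Frank and Peteranderl \cite{FP}. Combined with Theorem~\ref{T2}, a midpoint argument in the spirit of \cite{Ne} gives the following.

\begin{corollary}\label{Cor}
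If the modulus of convexity of $H$ is at least $c_Ht^r$ for some $r\ge2$, then $A(u)^{\max\{p,r\}}\le C(n,p,r,c_H)\,\delta(u)$.
\end{corollary}

The proofs reduce both theorems to isoperimetric estimates for the level sets of $u$. We parametrize the levels by the radial transport of \cite{CNV,CFMP} and split the deficit into three non-negative terms. A differential inequality then shows that the level sets have almost the same center. Following the asymmetry of individual level sets is also the strategy of Guerra, Machado and Ramos \cite{GMR} for the Faber--Krahn inequality.

The isoperimetric input is Proposition~\ref{P} below. It contains the quantitative isoperimetric inequality of \cite{FMP08} with a constant of order $n$, which two disjoint balls show to be optimal. It also contains the quantitative Wulff inequality of \cite{FMP10} with a constant of order $n^4$. It is related to the strong-form estimates of \cite{FJ,Ne16} and to the calibration argument of \cite{HL}. For general norms we adapt the transport proof of \cite{FMP10}. For the ball we borrow the truncation idea of \cite{DEFFL} and the continuity argument of \cite{Ch,DEFFL}. Polarization paths, and test fields obtained by inverting the spherical Laplacian, are also used in \cite{ZZ}.

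For general norms, sharp stability was known for $p=1$ \cite{FMP13} and for logarithmic Sobolev inequalities \cite{FHT}; we know of no such result for the Sobolev inequality with $p>1$. We do not claim that the factor $n^4$ is optimal. Note also that for $p>2$ the universal factor in Theorem~\ref{T1} becomes $C^p$ when the estimate is raised to the power $p$.

\section{Proof of Theorem \ref{T2}}

Throughout, $C$ and $c$ are positive universal constants. Let $K=\{\|x\|<1\}$, and scale the norm so that $|K|=1$. Put $z(x)=n\log\|x\|$ and $K_\tau=\{z<\tau\}$, so that $|K_\tau|=e^\tau$. The perimeter $P(E)=\int_{\partial^*E}H(\nu)$ satisfies the Wulff inequality $P(E)\ge n|E|^{1-1/n}$. For a bounded set of finite perimeter with $|E|=e^\tau$, define the dilation invariant quantities
\begin{gather*}
\iota(E)=\frac{P(E)}{n|E|^{1-1/n}}-1,\qquad N(E)=\frac{|E\setminus K_\tau|}{|E|},\\
\beta(E)=\frac1{|E|}\int_{E\Delta K_\tau}\min\{1,|z-\tau|\}\,dx .
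\end{gather*}
Clearly $cN^2\le\beta\le2N$. The following estimates are proved in Section~\ref{S4}.

\begin{proposition}\label{P}
For every such $E$,
\[
\min_yN(E-y)^2\le\Lambda_1n\,\iota(E),\qquad
\beta(E)\le\Lambda_2\big(\Lambda_1n\,\iota(E)+N(E)^2\big),
\]
with $\Lambda_1=Cn^3$ and $\Lambda_2=Cn$. For the Euclidean norm one can take $\Lambda_1=\Lambda_2=C$.
\end{proposition}

We assume $\Lambda_1,\Lambda_2\ge1$ and set $\Lambda=\Lambda_1\Lambda_2$. We also use the Hellinger distance $d(\mu_1,\mu_2)=\|\sqrt{\mu_1}-\sqrt{\mu_2}\|_2$ between probability densities. It does not increase under Markov kernels. Its square is bounded both by $\|\mu_1-\mu_2\|_1$ and by the relative entropy, and
\begin{equation}\label{swap}
\int\varphi\,\mu_1\le2\int\varphi\,\mu_2+2d(\mu_1,\mu_2)^2\qquad\text{if }0\le\varphi\le1 .
\end{equation}

\subsection{The extremal profile}
Let $a=n/p$, $b=n/p'$ and $k=1/b$, so that $a+b=n$ and $(1+k)n=n+p'$. For $s\in\R$ put
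\begin{gather*}
W=1+e^{ks},\qquad G=c_0W^{-n},\qquad g=e^sG,\\
\gamma=-G'/G=p'(1-1/W),\qquad w=\gamma g=g-g',
\end{gather*}
where $c_0$ is chosen so that $\int g=1$. We regard these also as functions on $\R^n$ through $s=z(x)$. Then $v_0=G^{1/p^*}$ belongs to $\M$ and $\|v_0\|_{p^*}=1$.

Both $g$ and $w$ are log-concave probability densities on $\R$. Under $w$, the variable $1/W$ has law $\mathrm{Beta}(a,b+1)$, and hence $\int Ww=p^*$. Differentiating $v_0$ shows that $H(\na v_0)^p$ is a constant multiple of $W\gamma G$; precisely,
\begin{equation}\label{v0}
H(\na v_0)^p=\Big(\frac n{p^*}\gamma g^{-1/n}\Big)^pG=S^p\,\frac{W\gamma}{p^*}\,G .
\end{equation}
The function $V=-\log w$ satisfies $V'=k(a-(n+1)/W)$ and $|V'''|\le kV''$. Let $s_*$ be its minimum point and let $\sigma=V''(s_*)^{-1/2}$. Then
\begin{equation}\label{sig}
\sigma^2=\frac{(p-1)(n+1)}{1+k},\quad k^2\sigma^2=\frac1a+\frac1{b+1}\le2,\quad V''\le\sigma^{-2}+k|V'|.
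\end{equation}
Let $\Pi(s)$ be the $w$-measure of the half-line $T_s$ that starts at $s$ and points away from $s_*$.

\begin{lemma}\label{Lw}
\emph{(i)} We have $c\le\sigma w\le C$ on $[s_*-20\sigma,s_*+20\sigma]$, and $V'(s_1)=-3/n$ for some $s_1\in[s_*-17\sigma,s_*]$.

\emph{(ii)} We have $\Pi\le Lg$, where $L=C(1+k)\sigma$.

\emph{(iii)} If $\varphi$ is locally Lipschitz and $\varphi(s_*)=0$, then
\[
\int\varphi^2w\le C\sigma^2\int(\varphi')^2w,\qquad\int|\varphi V'|\,w\le\int|\varphi'|\,w .
\]
\end{lemma}

\begin{proof}
(i) By \eqref{sig} and $|V'''|\le kV''$, we have $|\log(\sigma^2V''(s_*+\sigma t))|\le\sqrt2|t|$. This gives the bounds on $w$. Since $n+p'>4$, the equation for $s_1$ has a solution, and
\[
k(s_*-s_1)=\log\Big(1+\frac3{ap'}\Big)-\log\Big(1-\frac3{(b+1)p'}\Big)\le12k^2\sigma^2 .
\]

(ii) We have $\Pi=\int_{T_s}g-g(s)$ for $s<s_*$ and $\Pi=\int_{T_s}g+g(s)$ for $s>s_*$. By log-concavity, $\Pi/g$ decreases away from $s_*$. It is therefore at most $1/g(s_*)=\gamma(s_*)/w(s_*)$, and $\gamma(s_*)\le1+k$.

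(iii) Log-concavity likewise gives $\Pi\le C\sigma w$. Now use $\int\varphi^2w\le2\int|\varphi\varphi'|\Pi$. The second inequality follows from Fubini's theorem, since $|V'|w=|w'|$.
\end{proof}

\subsection{Splitting the deficit}
Until the last step of this section, $u\ge0$ is piecewise affine with compact support, $\na u\ne0$ a.e.\ on $\{u>0\}$, and $\|u\|_{p^*}=1$. Such functions are dense among the normalized non-negative ones. Put
\[
F=u^{p^*},\qquad\eta=p^*\delta(u),\qquad\eta_1=\frac\eta{p-1},\qquad\eps=(n+p')\eta .
\]
By \eqref{sig},
\begin{equation}\label{scales}
(1+L^2)\eta_1\le C\eps,\qquad\sigma^2\eta_1\le2n\eta .
\end{equation}
Define $t(s)$ and $E_s=\{F>t(s)\}$ by requiring $\int_{E_s}F=\int_{-\infty}^sg$. Set
\[
\zeta=\log|E_s|,\qquad f=te^\zeta,\qquad q=f/g,\qquad\mu=-t'e^\zeta .
\]
These functions are piecewise smooth in $s$, and differentiation gives
\[
\zeta'=1/q,\qquad\mu=g-f',\qquad\int\mu=1 .
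\]
Moreover $f(\pm\infty)=0$. Since $f\le\int_{-\infty}^sg\le c_0e^s$, we have $q^{1/n}\le W$. We write $\iota,N,\beta$ for the values of these functionals at $E_s$.

On $\{u>0\}$ define $s(x)$ by $t(s(x))=F(x)$. It has law $g$ under $F\,dx$. A bar denotes conditional expectation given $s(x)=s$. Let $\varrho(x)=e^{\zeta(s(x))/n}$ and $h=H(\na\varrho)$. The coarea formula gives $\overline h=1+\iota$. The chain rule gives $H(\na u)=\frac n{p^*}F^{1/p}f^{-1/n}\frac\mu g\,h$. By \eqref{v0}, this reads
\begin{equation}\label{Theta}
H(\na u)^p=S^p\,\frac{W\gamma}{p^*}\,\Theta^pF,\qquad\Theta=\theta h,\qquad\theta=q^{-1/n}\frac\mu w,
\end{equation}
where the functions of $s$ are evaluated at $s(x)$. Finally, let
\[
B(\lambda)=\lambda^p-1-p(\lambda-1),\qquad\psi(q)=q^{-1/n}-1+\frac{q^{1-1/n}-1}{n-1}.
\]

\begin{lemma}\label{Ld}
Each of $\int Ww\,\overline{B(\Theta)}$, $\int\iota\mu$ and $\int g\psi(q)$ is at most $\eta$. Moreover,
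\[
\int Ww\Big[\overline{(\sqrt\Theta-1)^2}+(\sqrt\theta-1)^2\Big]\le2\eta_1,\qquad d(\mu,w)^2\le2\eta_1 .
\]
\end{lemma}

\begin{proof}
We have $Ww\theta=c_0^{1/n}e^{s/n}f^{-1/n}(g-f')$, and this is integrable by \eqref{Theta} because $\theta\le\overline\Theta$. Integrate the term containing $f'$ by parts. The boundary terms vanish: $f\le1$, and $(f^{1-1/n})'\ge-f^{-1/n}\mu$ gives $c_0^{1/n}e^{s/n}f^{1-1/n}\le\int_s^\infty Ww\theta$. Subtracting the same identity for $q\equiv1$, we obtain $\int Ww(\theta-1)=\int Wg\psi(q)$.

By \eqref{Theta}, $\eta=\int Ww(\overline{\Theta^p}-1)$. Since $\overline\Theta=\theta(1+\iota)$ and $\overline{\Theta^p}\ge\theta^p$, it follows that
\begin{align*}
\eta&=\int Ww\,\overline{B(\Theta)}+p\int Ww\theta\,\iota+p\int Wg\psi(q),\\
\eta&\ge\int WwB(\theta)+p\int Wg\psi(q).
\end{align*}
Here $Ww\theta=Wq^{-1/n}\mu\ge\mu$, and
\[
B(\lambda)\ge(p-1)(\lambda\log\lambda-\lambda+1)\ge(p-1)(\sqrt\lambda-1)^2 .
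\]
With $\lambda=q^{1/n}$, Bernoulli's inequality gives $\psi(q)\ge(\lambda-1)^2/\lambda\ge(\sqrt\lambda-1)^2$. This proves all claims but the last. For that one, use $\mu=\theta\lambda w$, $\lambda\le W$ and $w\le p'g$:
\[
d(\mu,w)^2\le2\int w\big[\lambda(\sqrt\theta-1)^2+(\sqrt\lambda-1)^2\big]\le2\eta_1.\qedhere
\]
\end{proof}

\subsection{The main estimate}
Let $\vartheta=1-1/p^*=(1+k)/p'$. Define $\phi\ge0$ by $\phi(1)=0$ and $\phi'(\lambda)=\max\{-1,\min\{1,\vartheta\log\lambda\}\}$.

\begin{proposition}\label{Pm}
After a translation and a norm-preserving dilation of $u$, we have $\int G\phi(F/G)\,dx\le C\Lambda\eps$.
\end{proposition}

\begin{proof}
The integral is at most $2$, so we may assume $\eps\le c$. Translations and dilations leave $f,q,\mu$ unchanged, and dilations add a constant to $\zeta$. Dilate so that $\zeta(s_*)=s_*$.

\emph{Step 1: the radial profile.}
Let $r=\sqrt{\mu/w}-1$, so that $\int r^2w\le2\eta_1$. Since $(f-g)'=w-\mu$, Lemma~\ref{Lw}(ii) gives
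\[
|q(s)-1|\le\frac{2L}{\Pi(s)}\Big(\int_{T_s}|r|w+\eta_1\Big).
\]
Let $I_0$ be the interval $\{\Pi\ge C_1\eps\}$. If $C_1$ is large, the Cauchy--Schwarz inequality and \eqref{scales} give $|q-1|\le1/50$ on $I_0$. The classical Hardy inequality in the variable $\Pi$ gives
\[
\int_{I_0}(q-1)^2w\le CL^2\eta_1+CL^2\eta_1^2/\eps\le C\eps .
\]
Let $I\subset I_0$ be the largest interval containing $s_*$ on which $k|\zeta(s)-s|\le1$. Let $\hat s$ be the point of $I$ nearest to $s$, and put
\[
\xi(s)=\zeta(\hat s)-\hat s,\qquad Z(s)=s+\xi(s).
\]
Then $|\xi'|\le1/49$, and $Z=\zeta$ on $I$. Beyond any endpoint of $I$ that is not an endpoint of $I_0$, we have $k|\xi|=1$. Hence Lemma~\ref{Lw}(iii), \eqref{sig} and \eqref{swap} give
\begin{equation}\label{xi}
\int(\xi')^2w\le C\eps,\qquad\int\xi^2w\le C\sigma^2\eps,\qquad\int_{I^c}(w+\mu)\le C\eps .
\end{equation}
We bound $d^2$ by the relative entropy, and use $\int V'\xi w=\int\xi'w$ and $k|\xi|\le1$:
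\begin{equation}\label{KL}
\begin{split}
d(Z_\#w,w)^2&\le\int\big[V(s+\xi)-V(s)-\log(1+\xi')\big]w\\
&\le C\int\big[V''\xi^2+(\xi')^2\big]w\le C\eps .
\end{split}
\end{equation}
The last step uses \eqref{sig} and $k\int|V'|\xi^2w\le2k\int|\xi\xi'|w\le C\eps$. Consequently
\[
d(\zeta_\#\mu,w)\le d(\zeta_\#\mu,Z_\#\mu)+d(\mu,w)+d(Z_\#w,w)\le C\sqrt\eps .
\]
Let $F^*$ be the rearrangement of $F$ whose superlevel sets are the $K_{\zeta(s)}$. By the layer-cake formula, $F^*$ and $G$ are the images of $\zeta_\#\mu$ and $w$ under the Markov kernel $\tau\mapsto e^{-\tau}1_{K_\tau}$. As $\phi(\lambda)\le C(\sqrt\lambda-1)^2$, we conclude that
\begin{equation}\label{rad}
\int G\phi(F^*/G)\,dx\le Cd(F^*,G)^2\le C\eps .
\end{equation}

\emph{Step 2: a common center.}
Since $\eps\le c$, Lemma~\ref{Lw}(i), \eqref{xi} and \eqref{swap} show that $[s_1-\sigma,s_1]$ lies in $I$ and has $\mu$-measure at least $c$. It therefore contains a point $s_0$ with $\iota(s_0)\le C\eta$. By Proposition~\ref{P}, we can translate $u$ so that $N(s_0)^2\le C\Lambda_1n\eta$.

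Regard $N$ as a function of $\zeta$. The sets $E_s\cup K_\zeta$ and $E_s\cap K_\zeta$ increase and have volumes $e^\zeta(1\pm N)$. Hence $|dN/d\zeta|\le2$. These sets are sublevel sets of $\min\{\varrho,\|x\|\}$ and $\max\{\varrho,\|x\|\}$, whose gradients have $H$-length either $1$ or $h$. The coarea formula and the Wulff inequality thus give
\[
\frac d{d\zeta}\big[e^\zeta(1\pm N)\big]\ge e^\zeta\Big[(1\pm N)^{1-1/n}-\overline{(h-1)_+}\Big].
\]
Put $m=\min\{2,\overline{(h-1)_+}\}$. Since $(1+N)\log(1+N)\le1.39N$, we get
\begin{equation}\label{drift}
-m-\frac{1.39}nN\le\frac{dN}{d\zeta}\le m .
\end{equation}
From $h=\Theta/\theta$, distinguishing $\theta\le1/2$ from $\theta>1/2$, we find
\[
m^2\le C\Big[\overline{(\sqrt\Theta-1)^2}+(\sqrt\theta-1)^2\Big].
\]
So $\int m^2w\le C\eta_1$ by Lemma~\ref{Ld}.

Let $\hat N(s)=N(\hat s)$, and let $\Pi_0(s)$ be the $w$-measure of the half-line that starts at $s$ and points away from $s_0$. Log-concavity gives $\Pi_0\le C\sigma w$. For $s<s_0$ we also have $\Pi_0\le\frac n3w$, because $s_0\le s_1$. Integrate by parts on each side of $s_0$, using \eqref{drift} and $\zeta'\le50/49$ on $I$:
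\[
\int\hat N^2w\le N(s_0)^2+C\sigma\int\hat Nm\,w+2\cdot\frac{50}{49}\cdot\frac{1.39}3\int\hat N^2w .
\]
The last coefficient is below $0.95$. Hence, by \eqref{scales},
\begin{equation}\label{N}
\int\hat N^2w\le CN(s_0)^2+C\sigma^2\eta_1\le C\Lambda_1n\eta .
\end{equation}

\emph{Step 3: summing over the levels.}
We have
\[
\int G\phi(F/G)\,dx=\phi(0)+\int_0^\infty\!\!\int_{\{F>t\}}\phi'(t/G)\,dx\,dt,
\]
and the same formula holds for $F^*$. As a function of $z$, $\phi'(t/G)$ is bounded by $1$ and has Lipschitz constant at most $\vartheta p'=1+k$. Subtract its value at $z=\zeta(s)$ and use $|E_s|=|K_{\zeta(s)}|$. This gives
\[
\int G\phi(F/G)-\int G\phi(F^*/G)\le4\int\min\{1,(1+k)\beta\}\,\mu .
\]
By Proposition~\ref{P}, \eqref{swap} and \eqref{xi}, the last integral is at most
\[
(1+k)\Lambda n\int\iota\mu+2(1+k)\Lambda_2\int\hat N^2w+C\eps\le C\Lambda\eps .
\]
Together with \eqref{rad}, this proves the proposition.
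\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{T2}]
We prove the bound $C^p\Lambda(n+p')\delta$. Write $D=D(u,v_0)$ and $\phi_0(\lambda)=\vartheta+(1-\vartheta)\lambda-\lambda^{1-\vartheta}\ge0$. By \eqref{D},
\[
D=\delta+p\int(1-u/v_0)G=\delta+p\int G\phi_0(F/G).
\]
For $\lambda\ge1$ we have $\phi_0'\le\phi'$. For $\lambda\le1$, expanding in powers of $1-\lambda$ gives $\phi_0\le\vartheta(1-\lambda)^2\le2\phi$. Proposition~\ref{Pm} therefore yields
\begin{equation}\label{Dbd}
D\le Cp\Lambda\eps .
\end{equation}
If $p\le\max\{n/2,3/2\}$, then $p^*\le4p$ and \eqref{Dbd} suffices.

\emph{The case $p>\max\{n/2,3/2\}$.}
Since $n<2p$, it is enough to show $D\le C^n\delta$. Here $p'\le3$ and $1/p\le c_0\le2^n$. For $\tau\in(0,1)$ let $\varphi=(1-\tau-u/v_0)_+$ and $\Omega=\{\varphi>0\}$. We claim that if $\int_{\Omega^c}G\ge C_2^{-n}$, then
\begin{equation}\label{abs}
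p\int\varphi G\le\frac D2+\frac{C^n}{p^*}\int_\Omega G,
\end{equation}
with $C$ depending on $C_2$.

Inequality \eqref{tr} below, with $E=K$, bounds $\varphi-\varphi_0$ in $L^1(K)$ and on $\partial K$ by $C\int_KH(\na\varphi)$, for a constant $\varphi_0$. Outside $K$ we integrate along rays, using $\int_R^\infty Gr^{n-1}dr\le2^nR^nG|_{r=R}$ for $R\ge1$, where $r=\|x\|$. This gives $\int|\varphi-\varphi_0|G\le C^n\int H(\na\varphi)(1+\|x\|)G$. Since $\varphi=0$ on $\Omega^c$, the same bound holds for $\int\varphi G$.

Let $\Upsilon=6nv_0/(p^*(1+\|x\|))$. By \eqref{v0}, $H(\na v_0)\le\Upsilon$ and $G/p^*\le\Upsilon^p/S^p$. On $\Omega$ we have $v_0H(\na\varphi)\le H(\na u)+H(\na v_0)$. So for any $\lambda\ge8$,
\begin{align*}
\int\varphi G&\le C^n\int_\Omega\Big(1+\frac{H(\na u)}\Upsilon\Big)\frac G{p^*}\\
&\le C^n\frac{\lambda}{p^*}\int_\Omega G+\frac{C^n\lambda^{1-p}}{S^p}\int_{\{H(\na u)>\lambda\Upsilon\}}H(\na u)^p .
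\end{align*}
On the last set, the integrand defining $D$ is at least $(1-p8^{1-p})H(\na u)^p\ge H(\na u)^p/3$. Taking for $\lambda$ the $n$th power of a large constant proves \eqref{abs}.

Suppose first that $\eta\le c^n$, with $c$ small. Position $u$ as in Proposition~\ref{Pm} and define $\tau$ by $(1-\tau)^{p^*}=1/4$. Then
\[
\int_\Omega G\le C\int G\phi(F/G)\le C^n\eta\le1/2 .
\]
Off $\Omega$ we have $\phi_0(F/G)\le C\phi(F/G)/p^*$, as one sees by comparing derivatives. On $\Omega$ we have $\phi_0(F/G)\le\varphi+\tau\le\varphi+2/p^*$. Hence \eqref{abs} gives $D\le C^n\delta+D/2$.

Suppose now that $\eta\ge c^n$, and let $R=C^n(2+\eta)$ with $C$ large. Lemma~\ref{Ld} gives $\int gq^{-1/n}\le2+\eta$, so $f(s_2)\ge R^{-n}$ for some $s_2\in[-1,0]$. The levels $t\in(t(s_2)/2,t(s_2))$ have $\mu$-measure at least $f(s_2)/2$. So one of them gives a set $E=\{F>t\}$ with
\[
t|E|\ge R^{-n}/2,\qquad1+\iota(E)\le R^{n+1}.
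\]
Average the inequality $|E\setminus(E-y)|\le\|y\|P(E)/2$ over $y\in rK$, with $r=|E|/P(E)$. It follows that $E$ fills half of some translate of $rK$. Translate and dilate $u$ so that this translate is $K$. Then $|E|^{1/n}=n(1+\iota(E))$. Therefore $F/G\ge R^{-Cn^2}$ on $E$, and $\int_EG\ge C^{-n}$. So \eqref{abs} applies with some $\tau\le Cn^2(\log R)/p^*\le C^n\delta$. Since $1/p^*\le C^n\delta$, we obtain $D\le\delta+p\tau+p\int\varphi G\le C^n\delta+D/2$.

\emph{General $u$.}
By density the theorem holds for $u\ge0$, with the infimum taken over positive $v$. In general we may assume $m=\int u_-^{p^*}\le1/2$. Then
\[
1+\delta\ge(1+\delta(u_+))(1-m)^{1-p/n}+m^{1-p/n}.
\]
By concavity, $(1-m)^{1-p/n}+m^{1-p/n}-1\ge pm/n$. Hence
\begin{equation}\label{sign}
\delta(u_+)\le2\delta,\qquad pm\le n\delta,\qquad\|H(\na u_-)\|_p^p\le S^p(\delta+m).
\end{equation}
Let $\tilde u=u_+/\|u_+\|_{p^*}$, let $v\in\M$ be positive and normalized, and put $J=1-\int v^{p^*-1}\tilde u$. Since $\phi_0\geq0$ and $\phi_0(0)=\vartheta$, we have $J\ge\vartheta\int_{\{u\le0\}}v^{p^*}$. Young's inequality then gives $\int v^{p^*-1}u_-\le J+m$. Also $\int v^{p^*-1}u_+\ge1-J-m$. Thus $D(u,v)\le(1+2n)\delta+2D(\tilde u,v)$, which completes the proof.
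\end{proof}

\section{Proofs of Theorem \ref{T1} and Corollary \ref{Cor}}

\begin{proof}[Proof of the upper bound in Theorem \ref{T1}]
We write $|\cdot|$ for $H$, which is now a multiple of the Euclidean norm. The remainder $|y|^p-|x|^p-p|x|^{p-2}x\cdot(y-x)$ is at least $2^{1-p}|y-x|^p$ for $p\ge2$, by Clarkson's inequality. So the case $p\ge2$ follows from Theorem~\ref{T2}.

Let $p<2$ and put $\Xi=(1+k)^2n\delta$. We must show $A\le C\sqrt\Xi$, and may assume $\Xi\le c$. By Taylor's formula the remainder is at least $\frac{p-1}2(|x|+|y|)^{p-2}|y-x|^2$. Set
\[
U=|\na u|+|\na v|,\qquad\chi=|\na u-\na v|/U,\qquad d\pi=S^{-p}U^pdx .
\]
The measure $\pi$ has mass at most $C$, and
\begin{equation}\label{L2}
A(u)\le\|\chi\|_{L^p(\pi)},\qquad\|\chi\|_{L^2(\pi)}^2\le Cp'D(u,v).
\end{equation}
If $n\le8$, then $p'(n+p')\delta\le C\Xi$, and Theorem~\ref{T2} finishes the proof.

Let $n\ge8$, so that $\eta\le C\delta$ and $\eps\le C\Xi$. By \eqref{sign} and density, we may take $u$ as in Proposition~\ref{Pm} and $v=v_0$. Then $D\le C\Xi$ by \eqref{Dbd}. We claim that
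\begin{equation}\label{L1}
\big\||\na u|^p-|\na v_0|^p\big\|_1\le CS^p\sqrt\Xi .
\end{equation}
Assume this for the moment, and let $\nu,\nu_0$ be the directions of $\na u,\na v_0$. Then $\int|\na u||\na v_0|^{p-1}|\nu-\nu_0|^2\le2S^pD$, and
\[
|\na u-\na v_0|\le\big||\na u|-|\na v_0|\big|+\min\{|\na u|,|\na v_0|\}\,|\nu-\nu_0| .
\]
With \eqref{L1} and the Cauchy--Schwarz inequality, this gives $\|\chi\|_{L^1(\pi)}\le C\sqrt\Xi$. Interpolation with \eqref{L2} now yields
\[
A(u)\le\|\chi\|_{L^1(\pi)}^{1-2/p'}\|\chi\|_{L^2(\pi)}^{2/p'}\le C(p')^{1/p'}\sqrt\Xi\le C\sqrt\Xi .
\]

It remains to prove \eqref{L1}. Since $a\ge n/2\ge4$, the moments of the Beta law give
\[
\|W\|_{L^2(w)}\le C,\qquad\|W\gamma\|_{L^2(w)}\le C(1+k).
\]
Let $\mathsf e=Ww/p^*$, a probability density, and let $\Sigma(\tau)=e^{-\tau}\mathsf e(\tau)$. By \eqref{v0}, $|\na v_0|^p=S^p\Sigma(z)$.

Adding concentric balls to $\{u>0\}$, extend the sets $E_s$ to an increasing family $\tilde E_\tau$, $\tau\in\R$, with $|\tilde E_\tau|=e^\tau$. Put $\tilde\zeta(x)=\inf\{\tau:x\in\tilde E_\tau\}$ and $\tilde N(\tau)=N(\tilde E_\tau)$. As before, $\tilde N$ is $2$-Lipschitz. Let $\Psi=(W\gamma)(s(x))F/p^*$, extended by zero. We compare in turn $S^{-p}|\na u|^p$, $\Psi$, $\Sigma(\tilde\zeta)$ and $\Sigma(z)$.

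First, by \eqref{Theta}, Lemma~\ref{Ld} and $|\Theta^p-1|\le B(\Theta)+p|\Theta-1|$,
\[
\big\|S^{-p}|\na u|^p-\Psi\big\|_1=\int\mathsf e\,\overline{|\Theta^p-1|}\le C\sqrt\eps .
\]

Second, $\|\Psi-\Sigma(\tilde\zeta)\|_1=\|\zeta_\#\mathsf e-\mathsf e\|_1\le2\int_{I^c}\mathsf e+\|Z_\#\mathsf e-\mathsf e\|_1$. By Fubini's theorem, $|\mathsf e'|\le(k+|V'|)\mathsf e$, and Lemma~\ref{Lw}(iii) applied to $W\xi$,
\begin{align*}
\|Z_\#\mathsf e-\mathsf e\|_1&=\int|\mathsf e-\mathsf e(Z)Z'|\le C\int\big(\mathsf e|\xi'|+|\mathsf e'\xi|\big)\\
&\le C\int Ww\big(|\xi'|+k|\xi|\big).
\end{align*}
By \eqref{xi} and the Cauchy--Schwarz inequality, both terms are at most $C\sqrt\eps$.

Third, $\Sigma'=(k-\gamma)\Sigma$, so
\begin{align*}
\|\Sigma(\tilde\zeta)-\Sigma(z)\|_1&\le\int|\Sigma'(\tau)|\,|\tilde E_\tau\Delta K_\tau|\,d\tau\\
&=2\int|k-\gamma|\,\mathsf e\,\tilde N\le C(1+k)\|\tilde N\|_{L^2(w)} .
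\end{align*}
It thus suffices to show $\int\tilde N^2w\le Cn\eta$. If $k\le1$, then $\eps\le2n\eta$ and $\tilde N(Z)=\hat N$ on $I$, so this follows from \eqref{swap}, \eqref{xi}, \eqref{KL} and \eqref{N}. If $k\ge1$, use $|\tilde N-\hat N|\le2|s-\hat s|+2|\xi|$. Lemma~\ref{Lw}(iii) and \eqref{xi} give
\[
\int(\tilde N-\hat N)^2w\le C\sigma^2\eps=C(p-1)(n+1)\,n\eta\le Cn\eta,
\]
because $(p-1)n=p/k\le2$. We conclude by \eqref{N}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{T1}]
Let $u_0\in C_c^\infty$ be non-negative, and let $u=u_0-u_0(\cdot-y)$ with disjoint supports. Every $v\in\M$ has one sign, so $\|\na u-\na v\|_p\ge S\|u_0\|_{p^*}$. As $\delta(u_0)\to0$, we get $\liminf A(u)\ge2^{-1/p}$ and $\delta(u)\to2^{p/n}-1\le p/n$. Hence $\mathsf C(n,p)\ge n^{1/\alpha}/4$. This suffices unless $p'\ge2n$.

Let $p'\ge2n$, so that $b\le1/2$. Take $u_t=v_0(T_tx)$ with $T_t=\mathrm{diag}(e^t,e^{-t},1,\dots,1)$. Averaging $|T_t\omega|^p$ over $\omega\in\mathbb S^{n-1}$ gives $\delta(u_t)\le Ct^2/n$ for small $t$. In $\dot W^{1,p}$ and in polar coordinates,
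\[
u_t=v_0+t\varphi+o(t),\qquad\varphi=(\omega_1^2-\omega_2^2)\,r\partial_rv_0 .
\]
Consider the projection onto functions that are even in $x$ and odd under $x_1\leftrightarrow x_2$. It has norm one and fixes $\varphi$, and it annihilates $v_0$ and the tangent space of $\M$ at $v_0$. Any extremal within $O(t)$ of $v_0$ differs from $v_0$ by a tangent vector, up to $o(t)$. Hence $A(u_t)\ge t\|\na\varphi\|_p/\|\na v_0\|_p-o(t)$.

Now $\partial_r\varphi=p'(\omega_1^2-\omega_2^2)(1-Y)\partial_rv_0$, where $Y=a(1-1/W)$. Under the probability measure $S^{-p}|\na v_0|^pdx$, the variable $Y/a$ has law $\mathrm{Beta}(b+1,a-1)$. So $Y$ has density at least $c\sqrt y$ on $[0,1/2]$. The mean of $|\omega_1^2-\omega_2^2|$ is at least $c/n$. Thus $A(u_t)\ge ctp'/n$ for small $t>0$, and $\mathsf C(n,p)\ge cp'/\sqrt n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
By Figiel's theorem \cite{Fi}, the space $L^p(\R^n;(\R^n,H))$ has modulus of convexity of power type $\max\{p,r\}$. Let $\|u\|_{p^*}=\|v\|_{p^*}=1$ and $D(u,v)\le1$. Testing against $X_v$ and using \eqref{D} shows that the midpoint of the unit vectors $\na u/\|H(\na u)\|_p$ and $\na v/S$ has norm at least $1-D(u,v)$. Theorem~\ref{T2} now gives the result.
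\end{proof}

\section{Isoperimetric estimates}\label{S4}

In this section we prove Proposition~\ref{P}. By scaling and approximation, we may assume that $E$ is smooth and bounded with $|E|=|K|$. All volumes and perimeters are divided by $|K|$.

\subsection{Arbitrary norms}
By John's theorem we may assume $\|x\|\le|x|\le\sqrt n\|x\|$, so that $H\le\sqrt n|\cdot|$. We may also assume $0<\iota\le cn^{-4}$, since the other cases are trivial. Let $\pi$ be the measure $\frac1nH(\nu)\,d\mathcal H^{n-1}$ on $\partial E$. Its mass is $1+\iota$.

Let $\varphi:\overline E\to[0,1]$ be Lipschitz and vanish on at least half of $E$. For a.e.\ $t$, put $U=\{\varphi>t\}$, $m=|U|\le1/2$ and $P_t=P(U;E)/n$. The Wulff inequality for $U$ and for $E\setminus U$ gives
\[
\pi(U)+P_t\ge m^{1-1/n},\qquad1+\iota-\pi(U)+P_t\ge(1-m)^{1-1/n}.
\]
The sum of these yields $m\le n(2P_t+\iota)$, and the second yields $\pi(U)\le\iota+m+P_t$. Integrating in $t$, we obtain
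\begin{equation}\label{tr}
\int_E\varphi+\int\varphi\,d\pi\le C\int_EH(\na\varphi)+Cn\iota .
\end{equation}
The argument also applies to $E=K$, with $\iota=0$. It then gives the Poincar\'e, trace and relative isoperimetric inequalities in $K$ with a universal constant.

Take the Brenier map from a small neighborhood of $\overline E$ onto $K$. It is smooth in the interior because $K$ is convex \cite{Ca}. Multiplying it by a constant, we obtain a smooth map $T$ on $\overline E$ such that $\na T$ is symmetric and positive, $\det\na T=1$, and $\|T\|\le1+\iota$. By the divergence theorem,
\begin{equation}\label{gro}
\int_E(\dv T-n)+n\int(1+\iota-\|T\|)\,d\pi\le n(1+\iota)^2-n\le3n\iota .
\end{equation}
In terms of the eigenvalues of $\na T$, we have $\dv T-n=\sum_j(\lambda_j-1-\log\lambda_j)$. Split $\na T-\mathrm{Id}=M_1+M_2$ according to whether $|\lambda_j-1|\le1$ or not. Then $|M_1|^2+|M_2|\le C(\dv T-n)$ in the Hilbert--Schmidt norm.

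Translate $E$ so that every component of $Y=T-x$ has median zero on $E$. Apply \eqref{tr} to the $2n$ functions $\min\{1,(Y_i)_\pm^2\}$, and let $\Phi\ge\min\{1,|Y|^2\}$ be their sum. The $H$-lengths of their gradients add up to at most $2\sqrt{n\Phi}\,|M_1|+2n|M_2|$. Young's inequality and \eqref{gro} give
\[
\int_E\Phi+\int\Phi\,d\pi\le Cn^2\iota .
\]
Now $|\|x\|-1|\le|Y|+|\|T\|-1|$ and $\min\{1,|z|\}\le Cn|\|x\|-1|$. Using \eqref{gro} again, together with $\|T\|\le1+\iota$, we find
\[
\int\min\{1,z^2\}\,d\pi+|E\setminus K_1|\le Cn^4\iota .
\]

Let $\lambda(z)=z^2$ for $|z|\le1$ and $\lambda(z)=(2-|z|)_+$ otherwise. The field $\lambda(z)x/n$ has divergence $\lambda+\lambda'$ and vanishes on $\partial K$. The divergence theorem on $E\setminus K$ gives $\int_{E\setminus K}\min\{1,z\}\le Cn^4\iota$. Hence $N^2\le Cn^4\iota$, which is the first assertion.

In particular $E$ fills at least half of $K_{-1}$. The relative isoperimetric inequality then gives $|K_{-1}\setminus E|\le Cn\,\pi(K_{-1})\le Cn^5\iota$. The divergence theorem on $K\setminus E$ now yields $\beta\le Cn^5\iota$.

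We return to the original position of $E$. We have found $y$ with
\[
N(E-y)^2\le Cn^4\iota,\qquad\beta(E-y)\le Cn^5\iota .
\]
Let $\chi(x)=\max\{-1,\min\{1,z(x)\}\}$, which is $Cn$-Lipschitz for $\|\cdot\|$. Then $\beta(E)=\int(1_E-1_K)\chi$. Since $\int_K\chi(\cdot-y)\ge\int_K\chi$, we get
\[
\beta(E)\le\beta(E-y)+Cn\|y\|N(E).
\]
Slicing $K$ parallel to $y$ gives $\min\{1,\|y\|/2\}\le N(K+y)\le N(E)+N(E-y)$. If the right side is at least $1$, the second assertion follows from $\beta\le2$. Otherwise it follows from the last display. \qed

\subsection{The Euclidean norm}
By the previous subsection we may assume that $n$ exceeds a large universal constant. We take $K$ to be the Euclidean unit ball. Write $x=r\omega$, let $d\omega$ be the uniform probability measure on $\mathbb S^{n-1}$, and put
\[
\kappa=\frac2{n-1},\qquad\rho=r^{1/\kappa},\qquad\rho_0=\frac1{10},\qquad\rho_1=\frac54 .
\]
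From now on, integrals over subsets of $\R^n$ are taken with respect to $d\rho\,d\omega$. Normalized volume is $n\kappa\rho^{1+\kappa}d\rho\,d\omega$. Define
\[
\varphi(\omega)=\int_{\rho_0}^{\rho_1}(1_E-1_K)\,d\rho,
\]
and let $\mathsf P$ be the projection onto spherical harmonics of degree at most one.

\begin{lemma}\label{Lb}
There is a universal $\eps_0>0$ such that $N(E)<\eps_0$ implies $\beta(E)\le C\big(n\iota(E)+\|\mathsf P\varphi\|_2^2\big)$.
\end{lemma}

\begin{proof}
By approximation, we may assume that $\partial E$ is smooth and meets the spheres $\rho=\rho_0,\rho_1$ in null sets. Let $O(E)=P(K)^{-1}\int_{\partial E}(1-\nu\cdot\omega)$. Write $O(E)=O_0+O_1+O_2$ for the contributions of $\{\rho<\rho_0\}$, $\{\rho_0<\rho<\rho_1\}$ and $\{\rho>\rho_1\}$. The divergence theorem gives
\begin{equation}\label{osc}
P(E)/P(K)=O(E)+\int_E2\rho .
\end{equation}
Put $\ell(\rho)=2\rho(\rho^\kappa-1)$. Since $|E|=|K|$, it follows that $\iota=O(E)-\int_{E\Delta K}|\ell|$. Let $Q=|\ell|+\frac cn\min\{1,|z|\}\rho^{1+\kappa}$, with $c$ small. It suffices to prove
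\begin{equation}\label{goal}
\int_{E\Delta K}Q\le O(E)+\frac Cn\|\mathsf P\varphi\|_2^2 .
\end{equation}

\emph{Step 1: a spectral gap.}
Let $\bar\varphi$ be the mean of $\varphi$, and solve $-\Delta\Psi=\varphi-\bar\varphi$ on the sphere. The heat semigroup satisfies
\[
|\na e^{t\Delta}\varphi|^2\le\frac{n-2}{e^{2(n-2)t}-1}\|\varphi\|_\infty^2
\]
by \cite[Section 4.7]{BGL}. Integrating in $t$ gives $|\na\Psi|\le C/\sqrt n$. The field $Y=-4\na\Psi(\omega)/\rho$ is orthogonal to $\omega$, so
\[
1-\nu\cdot\omega=\tfrac12|\nu-\omega|^2\ge Y\cdot\nu-\tfrac12|Y|^2\,\nu\cdot\omega-\tfrac12|Y|^2(1-\nu\cdot\omega).
\]
Integrate over $\partial E\cap\{\rho_0<\rho<\rho_1\}$ and divide by $P(K)$. By the divergence theorem, the first term gives $4\kappa\|\varphi-\bar\varphi\|_2^2$. The second has integral at most $8\|\na\Psi\|_2^2$, since entries and exits alternate along each ray. The third has integral at most $CO_1/n$. The first two nonzero eigenvalues of $-\Delta$ are $n-1$ and $2n$. Hence, for large $n$,
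\begin{equation}\label{gap}
O_1\ge\frac{3.9}n\|\varphi\|_2^2-\frac Cn\|\mathsf P\varphi\|_2^2 .
\end{equation}

\emph{Step 2: the region $\rho<\rho_1$.}
We have $1-\nu\cdot\omega\ge2(\nu\cdot\omega)_-$. So a point at which an outgoing ray enters $E$ contributes at least $2\rho^2\,d\omega$ to $O(E)$. Let $\mathcal B$ be the set of directions whose ray enters $E$ at some $\rho\in(\rho_0,\rho_1+1)$. Then $|\mathcal B|\le50\,O(E)$.

For $\rho\le\rho_1$ we have $Q\le\frac{5.2}n|\rho-1|$, and for $\rho\le\rho_0$ we have $Q\le3\rho$. Suppose that a ray is in $E$ at $\rho_0$. Then its part in $\{\rho<\rho_0\}\setminus E$ lies below its last entry point $\rho_e<\rho_0$, and contributes at most $\frac32\rho_e^2$ to the integral of $Q$. These contributions total at most $\frac34O_0$.

The remaining contribution of any ray is at most $3/n$. If $\omega\notin\mathcal B$, there are two possibilities. Either the ray is in $E$ at $\rho_0$, in which case it meets $E\cap\{\rho_0<\rho<\rho_1\}$ in $(\rho_0,1+\varphi)$ and contributes at most $2.6\varphi^2/n$. Or $\varphi=-0.9$, and it contributes at most $2.6/n\le3.3\varphi^2/n$. Therefore
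\begin{equation}\label{in}
\int_{(E\Delta K)\cap\{\rho<\rho_1\}}Q\le\frac34O_0+\frac{3.3}n\|\varphi\|_2^2+\frac3n|\mathcal B| .
\end{equation}

\emph{Step 3: the region $\rho>\rho_1$.}
Let $E_2=E\cap\{\rho>\rho_1\}$, and let $E'$ be its image under $\rho\mapsto\rho'=\rho-\rho_1$. Let $(\nu_1,\nu_2)$ be the unit normal in the product metric $d\rho^2+d\omega^2$. In that metric the density of $O$ is
\[
\rho\sqrt{\rho^2\nu_1^2+\kappa^2|\nu_2|^2}-\rho^2\nu_1,
\]
which is nondecreasing in $\rho$. Hence $O(E')\le O_2$. The normalized volume $m$ of $E'$ is at most $N$. By \eqref{osc}, the isoperimetric inequality, and $n\kappa\ge2$,
\[
O_2\ge m^{1-1/n}-\int_{E'}2\rho\ge\int_{E_2}\Big[\ell(\rho')+\frac{2\log(1/N)}n(\rho')^{1+\kappa}\Big].
\]
On $E_2$ we have $\ell(\rho)-\ell(\rho')\le C\rho^{1+\kappa}/n$ and $\ell(\rho')\le2\rho^{1+\kappa}$. So
\[
\Big(1-\frac{200}n\Big)O_2-\int_{E_2}Q\ge\frac1n\int_{E_2}\big[\log(1/N)(\rho')^{1+\kappa}-C\rho^{1+\kappa}\big].
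\]
Given $\eps_1\in(0,1)$, the integrand is non-negative for $\rho'\ge\eps_1$ once $\eps_0$ is small. A ray that meets $E_2$ where $\rho'<\eps_1$ either lies in $\mathcal B$ or has $\varphi=1/4$. The right side is therefore at least $-C\eps_1(|\mathcal B|+16\|\varphi\|_2^2)/n$. For a small universal $\eps_1$, we get
\[
\int_{E_2}Q\le\Big(1-\frac{200}n\Big)O_2+\frac{0.1}n\|\varphi\|_2^2+\frac1n|\mathcal B| .
\]
Add this to \eqref{in}, and use \eqref{gap} and $4|\mathcal B|\le200\,O(E)$. For large $n$ this gives \eqref{goal}.
\end{proof}

We can now prove the second assertion of Proposition~\ref{P}. If $N\ge\eps_0$, it follows from $\beta\le2N$. Otherwise, note that $\|l\|_4\le C\|l\|_2$ for affine functions $l$ on the sphere. By duality,
\[
\|\mathsf P\varphi\|_2^2\le C\|\varphi\|_{4/3}^2\le C\|\varphi\|_1\|\varphi\|_2\le CN\sqrt\beta .
\]
Lemma~\ref{Lb} then gives $\beta\le C(n\iota+N^2)$.

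For the first assertion, let $\chi=1-1/\rho$ for $\rho_0\le\rho\le\rho_1$, extended by constants. The quantity $\beta_0(E)=|K|^{-1}\int(1_E-1_K)\chi\,dx$ is comparable to $\beta(E)$. Let $\mathfrak m(E)=\min_y\beta_0(E-y)$. It is continuous in $L^1$, and it suffices to prove $\mathfrak m(E)\le Cn\iota(E)$.

Translate $E$ so that the minimum is attained at $y=0$. Stationarity in $y$ says that $\int\omega\,\varphi\,d\omega=0$, so $\mathsf P\varphi=\bar\varphi$. The volume constraint gives
\[
|\bar\varphi|=\Big|\int(1_E-1_K)\big(1_{\{\rho_0<\rho<\rho_1\}}-\rho^{1+\kappa}\big)\Big|\le C\beta .
\]
If $\mathfrak m(E)\le\mathfrak m_0$, a small universal constant, then Lemma~\ref{Lb} applies and gives $\beta\le Cn\iota+C\beta^2$. Hence $\mathfrak m(E)\le Cn\iota(E)$. This holds for every bounded set of finite perimeter with $\mathfrak m\le\mathfrak m_0$.

Finally, suppose $\mathfrak m(E)>\mathfrak m_0$. Polarizations preserve volume and do not increase perimeter, and finitely many of them bring $E$ arbitrarily close to a ball in $L^1$ \cite{BS}. Each polarization is joined to the identity by an $L^1$-continuous path of polarizations, obtained by moving its hyperplane in from far away. So some set $E''$ along the resulting path has $\mathfrak m(E'')=\mathfrak m_0$ and $\iota(E'')\le\iota(E)$. Then $\mathfrak m_0\le Cn\iota(E)$. Since $\mathfrak m(E)\le C$, the proof is complete. \qed

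\end{document}
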